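# Parameterized Disjoint Paths: An Almost Quadratic Lower Bound on the Exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

Given an undirected graph and $k$ pairs of terminals, DISJOINT PATHS asks whether the pairs can be joined by vertex-disjoint paths. Robertson and Seymour showed that the problem is fixed-parameter tractable, but known lower bounds have left open whether it can be solved in time $2^{O(k)}n^{O(1)}$.

We answer this question negatively under the Satisfiability Hypothesis of Stearns and Hunt, and in fact rule out time $2^{O(k^{2-\varepsilon})}n^{O(1)}$ for every $\varepsilon>0$. We do not assume the ETH. The same bound follows for testing whether a $k$-vertex graph is a minor, or a topological minor, of the input graph.

Our main tool is a polynomial-time reduction that turns a binary CSP with $\kappa$ constraints over a domain of size $N$ into an instance of DISJOINT PATHS with only $O(\kappa+\log N)$ terminal pairs.

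**Keywords:** Disjoint paths, Graph minors, Parameterized lower bounds, Satisfiability Hypothesis

## 1 Introduction

We study DISJOINT PATHS, where we are given an undirected $n$-vertex graph $G$ and $k$ pairs of terminals, all distinct, and we are asked for $k$ paths such that (i) every pair is joined by one of the paths, and (ii) no two paths share a vertex. The problem is NP-complete [10]. Its $f(k)n^3$ algorithm, due to Robertson and Seymour [22], is the algorithmic core of the Graph Minors series and one of the founding results of parameterized complexity.

The function $f$ in this algorithm is notoriously large, and much work has gone into reducing it. In this paper we ask how large it has to be.

**Previous work.** The dependence on the size of the graph was improved to quadratic by Kawarabayashi, Kobayashi, and Reed [11], and to almost linear by Korhonen, Pilipczuk, and Stamoulis [12]. As for the dependence on $k$, Cavallaro et al. [6] recently bounded the linkage function by $2^{\mathrm{poly}(k)}$, which makes the irrelevant vertex approach doubly exponential. On planar graphs the problem can be solved in time $2^{O(k^2)}n^{O(1)}$ [17], and even $2^{O(k^2)}n$ [7].

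Much less is known from below. The standard reductions from 3-SAT use a number of terminals linear in the size of the formula, so they are compatible with a $2^{O(k)}n^{O(1)}$ algorithm. The slightly super-exponential lower bound of Lokshtanov, Marx, and Saurabh [16] concerns the parameter pathwidth, and its instances have polynomially more terminals than their width (see [5]). The linkage function is known to be exponential [1, 2], but this limits only one algorithmic technique. To the best of our knowledge, no super-exponential lower bound in terms of $k$ was known.

The choice of complexity assumption needs a comment. Two refutations of the Exponential Time Hypothesis (ETH) were announced in October 2026 (see [13, 19]). The announced algorithms are only slightly subexponential. They leave intact the older and weaker *Satisfiability Hypothesis* (SH) of Stearns and Hunt [24], which is advocated as a replacement in [19]. It states that 3-SAT with $m$ clauses has no $2^{O(m^{1-\varepsilon})}$ algorithm for any $\varepsilon>0$. This is the only assumption we use.

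**Our contribution.** We show that, under the SH, DISJOINT PATHS cannot be solved in time $2^{O(k^{2-\varepsilon})}n^{O(1)}$ (Theorem 10). Hence the problem is neither single-exponential nor slightly super-exponential. For these two conclusions much less than the SH is needed: a $2^{O(k\log k)}n^{O(1)}$ algorithm would solve 3-SAT in time $2^{O(\sqrt m\log^{3/2}m)}$. We also transfer the bound to minor and topological minor testing (Theorem 11).

Our construction resembles the one behind the lower bound of Lampis, Melissinos, and Vasilakis [14] for MAX MIN FVS parameterized by vertex cover. In their reduction, a single vertex represents a whole block of Boolean variables by choosing *which member of a shared set of targets it is connected to*. The targets are paid for once, however many vertices choose among them. The parameter is therefore the number of choosers *plus* the cost of the targets. In [14] each target adds to the parameter, so there are polynomially many of them and the gain is a logarithmic factor.

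Our reduction has exponentially many targets. A construction of Adler et al. [1, 2] forces $w+1$ paths to run through a disc $2^{w+1}-1$ times, and we use the gaps between these runs as targets. One further terminal pair then chooses a gap, and so represents $\Theta(w)$ variables. Taking about $w$ such pairs gives a quadratic gain.

Two difficulties remain. First, we must compare the choices using a constant number of terminals per comparison. Second, the comparisons form a highly non-planar pattern, whereas the construction of [1, 2] depends on planarity. We solve the second problem by working on a surface of large genus, with additional terminal pairs whose paths cut the surface back into a disc *however they are routed*.

**Other relevant work.** The closest earlier work is that of Włodarczyk and Zehavi [25] on kernelization hardness of PLANAR DISJOINT PATHS. They used the construction of [1, 2] to simulate exponentially large demands in a non-crossing flow problem, and we borrow this use of it. Their reduction increases the parameter polynomially, which suffices for kernelization but does not give a super-exponential time bound. Kernelization hardness on general graphs was shown in [4]. Our level function is a simple form of the homological view of disjoint paths due to Schrijver [23]. The embedding of a formula into a sparse CSP in Section 4 is known: it goes back to Marx [18], and Beneš networks were used for this purpose in [8]. Finally, Molter [21] recently based several lower bounds, including ones for width parameters, on $\mathrm{FPT}\ne\mathrm{W}[1]$.

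## 2 Preliminaries

For integers $a,b$ we write $[a,b]=\{a,\dots,b\}$ and $[b]=[1,b]$. An instance of BINARY CSP consists of variables with domain $[0,N-1]$ and of $\kappa$ constraints. Each constraint specifies two variables and the set of pairs of values they may take. We assume that every variable occurs in a constraint.

We use elementary topology of compact surfaces [20]. All curves are simple and piecewise linear. A *cross-cut* is a curve that meets the boundary of the surface exactly in its two ends. We need the following facts.

- A cross-cut of a disc divides the rest of the disc into two parts. Two boundary points lie in different parts if and only if they alternate with the ends of the cross-cut.
- Cutting along a cross-cut increases the Euler characteristic by one.
- A connected compact surface with non-empty boundary and Euler characteristic $1$ is a disc.

A *map* on a surface is a multigraph drawn without crossings that contains the boundary of the surface and whose faces are open discs. Each face can be represented by a round disc whose boundary circle follows the boundary walk of the face. A vertex or an edge may appear on this circle more than once.

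In Section 4 we use the following classical result.

**Theorem 1** (Beneš [3], see also [15, Section 3.2]). *For every power of two $\rho\ge2$ there is a connected graph with $O(\rho\log\rho)$ edges, $\rho$ input vertices, and $\rho$ output vertices, in which every matching between inputs and outputs can be realized by vertex-disjoint paths. The graph and the paths can be computed in polynomial time.*

## 3 Reduction from Binary CSP

This section is devoted to the following unconditional statement, from which our lower bounds are derived.

**Theorem 2.** *Given an instance of BINARY CSP with $\kappa$ constraints and domain size $N\ge2$, one can construct, in time polynomial in $\kappa+N$, an equivalent instance of DISJOINT PATHS with $O(\kappa+\log N)$ terminal pairs.*

We first explain informally how the reduction works. Using $O(\log N)$ pairs, we force $D=\Theta(N^2)$ disjoint subpaths, called strands, to cross a rectangle from left to right. The *level* of a point is the number of strands below it. No other path can cross a strand, so every other path stays at one level, and thereby stores a number.

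To restrict this number to a list, we make one terminal of the path adjacent only to positions that have an allowed level. To compare numbers, we force a path of level $c$ through a narrow passage between two points of levels $a$ and $b$. Then at least $|a-c|+|c-b|$ runs of strands must also use the passage, so its width imposes a linear inequality. To compare numbers stored far apart, we glue together two intervals of the top side of the rectangle and build the passage across them.

### 3.1 Preliminary Tools

We need three tools: an arithmetic version of CSP, the gadget that creates the strands, and a lemma showing that the gluing does no harm.

**CSP variant.** We will reduce from the following problem.

> **LIST INEQUALITIES**
>
> **Instance:** An integer $U\ge1$; $3r$ variables partitioned into ordered triples $(x_i,y_i,z_i)$, $i\in[r]$; lists $L_i\subseteq[0,U]$, $i\in[r]$; and a set $\mathcal P$ of $q$ pairs of distinct variables, such that every variable belongs to some pair.
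>
> **Goal:** Assign integers to the variables so that $x_i\in L_i$ and $x_i+y_i+2z_i\le 2U$ for all $i\in[r]$, and $u+v\ge U$ for all $\{u,v\}\in\mathcal P$.

A solution is *bounded* if all its values belong to $[0,U]$.

**Lemma 3.** *Given an instance of BINARY CSP, one can construct in time polynomial in $\kappa+N$ an instance of LIST INEQUALITIES with $r,q=O(\kappa)$ and $U=2N^2$, such that (i) if the CSP is satisfiable, then there is a bounded solution, and (ii) if there is any solution, then the CSP is satisfiable.*

*Proof.* Replace every CSP variable by a left and a right copy, joined by an equality constraint. Let every original constraint join the left copy of its first variable to the right copy of its second. There are now at most $3\kappa$ constraints, each between a left and a right variable.

Introduce the following *main variables*:

- for each left variable, one with list $\{2a: a\in[0,N-1]\}$;
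- for each right variable, one with list $\{2Nb: b\in[0,N-1]\}$;
- for each constraint, with relation $R$, one with list $\{a+Nb:(a,b)\in R\}$.

For a constraint, let $\gamma$ be its main variable and let $\alpha,\beta$ be those of its left and right variable. Since representations in base $N$ are unique, the CSP is satisfiable if and only if the main variables can take values from their lists such that $\alpha+\beta=2\gamma$ for every constraint.

For each main variable $\xi$, create a triple $(\xi,\xi',\bar\xi)$ with the list of $\xi$, and the pair $\{\xi',\bar\xi\}$. For each constraint, create two triples $(x,y,z)$ and $(x',y',z')$ with list $[0,U]$, and the pairs
$$\{x,\bar\alpha\},\ \{y,\bar\beta\},\ \{z,\gamma\},\qquad \{x',\alpha\},\ \{y',\beta\},\ \{z',\bar\gamma\}.$$

For (i), take values of the main variables that satisfy all equations. Set $\xi'=\xi$, $\bar\xi=U-\xi$, $(x,y,z)=(\alpha,\beta,U-\gamma)$, and $(x',y',z')=(U-\alpha,U-\beta,\gamma)$. All values lie in $[0,U]$ and all inequalities hold with equality.

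For (ii), subtracting $\xi'+\bar\xi\ge U$ from $\xi+\xi'+2\bar\xi\le2U$ gives $\bar\xi\le U-\xi$ for every main variable $\xi$. Hence $x\ge\alpha$, $y\ge\beta$, and $z\ge U-\gamma$, so the triple $(x,y,z)$ gives $\alpha+\beta\le2\gamma$. Likewise $x'\ge U-\alpha$, $y'\ge U-\beta$, and $z'\ge\gamma$, so the triple $(x',y',z')$ gives $2\gamma\le\alpha+\beta$. ∎

**Rulers.** The next gadget is a topological form of the construction in [1, 2]. A *ruler of order $w\ge1$* is a disc with boundary points
$$s_0,\ s_1,\ b_0,\ s_2,\ b_1,\ \dots,\ s_w,\ b_{w-1},\ b_w$$
in this cyclic order, together with disjoint curves $g_1,\dots,g_w$, called *slits*. The slit $g_j$ meets the boundary only in its end $b_j$, and its other end is denoted by $t_j$. We set $t_0=b_0$ and regard this single point as a slit $g_0$. Let $\lambda$ be a cross-cut that separates $g_w$ from all other slits and from all points $s_j$.

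**Lemma 4.** *A ruler contains disjoint curves $P_0,\dots,P_w$, where $P_j$ joins $s_j$ to $t_j$ and meets the boundary only in its ends, such that their union meets the interior of each $g_j$ in exactly $2^j-1$ points and $\lambda$ in exactly $2^{w+1}-1$ points, all of which are crossings.*

*Proof.* The ruler together with $\lambda$ is unique up to homeomorphism, so we may draw the slits along with the curves. Start with any cross-cut $P_0$ from $s_0$ to $b_0$.

Suppose that $P_0,\dots,P_j$ and $g_0,\dots,g_j$ have been drawn. The frontier of a thin neighborhood of $g_j$ is a cross-cut $\mu_j$ with one end just before $b_j$ and one end just after it. The curves cross $\mu_j$ twice for each crossing with $g_j$, and once more near $t_j$. This makes $2(2^j-1)+1=2^{j+1}-1$ crossings.

If $j=w$, set $\lambda=\mu_w$. Otherwise call the two ends of $\mu_j$ respectively $s_{j+1}$ and $b_{j+1}$, and pick $t_{j+1}$ on $\mu_j$ between $s_{j+1}$ and the first crossing. Let $P_{j+1}$ be the part of $\mu_j$ from $s_{j+1}$ to $t_{j+1}$, and let $g_{j+1}$ be the remaining part. The boundary points appear in the required order. ∎

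**Seams.** Let $\Delta$ be a rectangle with $2q$ disjoint closed intervals in the interior of its top side, grouped into $q\ge1$ pairs. Identify the two intervals of each pair, reversing the left-to-right direction. The result is a connected orientable surface $\Sigma$ of Euler characteristic $1-q$. Each identified pair of intervals is a cross-cut of $\Sigma$, which we call a *seam*.

Cutting along the seams gives back $\Delta$. The next lemma says that only the ends of the seams matter for this.

**Lemma 5.** *Let $\gamma_1,\dots,\gamma_q$ be disjoint cross-cuts of $\Sigma$, where $\gamma_i$ has the same ends as the $i$-th seam. Cutting $\Sigma$ along them gives a disc $\Sigma'$. Its boundary is obtained from that of $\Delta$ by replacing the two intervals of the $i$-th pair with the two copies of $\gamma_i$, for every $i\in[q]$.*

*Proof.* Orient $\Sigma$, and hence its boundary. The ends of the seams divide the boundary into directed segments. At each such end, exactly one segment arrives and exactly one leaves.

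The oriented boundary of $\Sigma'$ is traced as follows. We follow a segment until it arrives at an end of some $\gamma_i$, follow a copy of $\gamma_i$ to its other end, and continue on the segment that leaves that end. The order in which the segments are visited therefore depends only on the ends of the $\gamma_i$. It is thus the same as when we cut along the seams. Consequently the boundary of $\Sigma'$ is a single circle of the stated form.

Since $\Sigma$ is connected, every component of $\Sigma'$ has non-empty boundary, so $\Sigma'$ is connected. Its Euler characteristic is $(1-q)+q=1$, hence it is a disc. ∎

The left, bottom, and right sides of $\Delta$ are thus also parts of the boundary of $\Sigma'$. We call the remaining part the *top* of $\Sigma'$. It contains both copies of every $\gamma_i$.

### 3.2 Construction

Consider an instance of LIST INEQUALITIES. Let $w$ be the least positive integer such that $D=2^{w+1}-1$ exceeds $2U$. We construct a map, assign capacities to its edges, choose the terminals, and finally turn the map into a graph.

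**The map.** Divide a rectangle $\Delta$ into $r+2$ *rooms* by vertical edges $\Lambda_1,\dots,\Lambda_{r+1}$, numbered from left to right.

The two outer rooms hold a ruler of order $w$. Place $s_0,s_1,b_0,\dots,s_w,b_{w-1}$ from bottom to top in the interior of the left side, and draw the slits $g_1,\dots,g_{w-1}$ as edges inside the leftmost room. Place $b_w$ in the interior of the right side, and draw $g_w$ inside the rightmost room.

A *lens* consists of two edges with the same two ends, its *corners*, which bound a disc with exactly one vertex in its interior, its *center*. The room between $\Lambda_i$ and $\Lambda_{i+1}$ represents the triple $(x,y,z)=(x_i,y_i,z_i)$, as follows (see Figure 1).

- Place vertices $p_x,p_y,o_i,p_z$ from left to right on a horizontal line.
- Add a thin lens $A_i$ with corners $p_x,p_y$ and center $c_i$, and a thin lens $B_i$ with corners $o_i,p_z$ and center $c'_i$. Join each center to the left corner of its lens by an edge.
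- Place a vertex $f_i$ on the bottom side, below $c'_i$.
- For each $v\in\{x,y,z\}$ and each pair of $\mathcal P$ containing $v$, reserve an interval on the top side of the room. Place five vertices $e_0,\dots,e_4$ on it from left to right, with $e_0,e_4$ at its ends, and join all five to $p_v$. The intervals are disjoint and avoid the corners of the room. Those of $x$ come first, then those of $y$, then those of $z$, so that no edges cross.

```
 +---[intervals of x]--[intervals of y]--------[intervals of z]---+
 |         \\|//           \\|//                    \\|//         |
 |           |   .-------.   |            .-------.   |           |
 *..........p_x(    c_i    )p_y      o_i(   c'_i    )p_z          |
 |               '---:---'            :   '---:---'               |
 |                   :................:       :                   |
 +-------------------------------------------f_i------------------+
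Λ_i                                                          Λ_{i+1}
```

*Figure 1: The room of a triple. Dotted lines show the intended routes of three paths and are not edges of the map. The edges at the centers are omitted.*

Every variable belongs to a pair, so this plane graph, which includes the boundary of $\Delta$, is connected. Hence its faces inside $\Delta$ are discs.

Now, for each $\{u,v\}\in\mathcal P$, glue its two intervals into a seam, identifying $e_j$ of one with $e_{4-j}$ of the other. We keep the names of the first interval. Erase the four edges on the seam. This merges eight triangular faces in pairs, so all faces remain discs. Then suppress $e_1$ and $e_3$, which now have degree two. This creates two edges between $p_u$ and $p_v$, which form a lens $C_{uv}$ with center $e_2$. We obtain a map $M$ on a surface $\Sigma$ as in Lemma 5.

**Capacities.** The edges of $M$ receive the following capacities.

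| Edge | Capacity |
|---|---|
| on the boundary of $\Sigma$ | $0$ |
| slit $g_j$, $j\in[w]$ | $2^j-1$ |
| $\Lambda_i$, $i\in[r]$ | $D+1$ |
| either edge of a lens $A_i$ or $B_i$ | $2U+1$ |
| either edge of a lens $C_{uv}$ | $2D-3U+1$ |
| any other edge | $D$ |

In the interior of each edge we mark as many points as its capacity, and call them *ports*. For $i\in[r]$, the ports of $\Lambda_i$ are numbered $0,\dots,D$ from bottom to top.

**Terminals.** We use the following terminal pairs.

- The *ruler pairs* $(s_j,t_j)$, for $j\in[0,w]$.
- For each $i\in[r]$, the *choice pair* $(a_i,p_{x_i})$, where $a_i$ is a new vertex that is not drawn on $\Sigma$.
- For each $i\in[r]$, the *transfer pair* $(o_i,c_i)$ and the *floor pair* $(f_i,c'_i)$.
- For each seam, the two *guard pairs* $(e_0,e_2)$ and $(e_2,e_4)$.

Their number is
$$k=w+1+3r+2q. \tag{1}$$

**The graph.** Represent each face of $M$ by a round disc, and mark on its circle all occurrences of ports and terminals. Join every two marked points by a straight chord, and make every crossing of chords a vertex. Taken over all faces, this gives a multigraph drawn on $\Sigma$ without crossings, whose vertices are the ports, the terminals on $\Sigma$, and the crossings. Subdivide every edge twice to obtain a simple graph $G_0$. The edges of $M$ are not edges of $G_0$. Observe that

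> $(\ast)$ the drawing of $G_0$ meets $M$ only in ports and terminals. In particular, it meets the boundary of $\Sigma$ only in terminals.

To obtain $G$ from $G_0$, add each $a_i$ and make it adjacent to the ports of $\Lambda_i$ whose numbers belong to $\{U+c: c\in L_i\}$. Finally, replace each vertex $e_2$ by two twins with the same neighborhood, one for each of its guard pairs, so that all terminals are distinct.

We always draw the two twins at the same point. In a solution, the two guard paths of a seam then form a single curve from $e_0$ through $e_2$ to $e_4$. We call this curve a *guard*.

### 3.3 Correctness

We begin with the structure of an arbitrary solution of the DISJOINT PATHS instance. Fix one, and let $P_j$ be its path from $s_j$ to $t_j$. By $(\ast)$, the guards are disjoint cross-cuts with the same ends as the seams. By Lemma 5, cutting along them gives a disc $\Sigma'$. The other paths avoid the guards, so apart from the vertices $a_i$ and their edges they lie in $\Sigma'$.

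**Lemma 6.** *There are $D$ cross-cuts of $\Sigma'$, called strands, such that:*

1. *each strand joins a point of the left side to $b_w$ and is contained in the union of the slits and of $P_0,\dots,P_w$;*
2. *two strands have no common point outside the slits;*
3. *no path of the solution other than $P_0,\dots,P_w$ meets a strand.*

*Proof.* We prove the following for all $j\in[0,w]$, by induction.

- (a) Every port of $g_0,\dots,g_j$ lies on one of $P_0,\dots,P_j$.
- (b) Cutting $P_0,\dots,P_j$ at these ports gives $2^{j+1}-1$ pieces. Each has one end on $g_j$ and the other in $\{s_0,\dots,s_j\}\cup g_0\cup\dots\cup g_{j-1}$.

Both statements hold for $j=0$. Suppose that they hold for some $j$. By (a) and $(\ast)$, and since $t_0,\dots,t_j$ are ends of $P_0,\dots,P_j$, no other path meets $g_0,\dots,g_j$. In particular no guard does, so these slits are intact in $\Sigma'$. A piece $Q$ meets them only in its ends. Extending $Q$ along the slits that contain its ends therefore gives a cross-cut $\hat Q$ of $\Sigma'$ from $b_j$ to a point of $\{s_0,\dots,s_j,b_0,\dots,b_{j-1}\}$.

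Assume $j<w$. Let $g$ be the part of $g_{j+1}$ from $t_{j+1}$ to the first point that lies on a guard, or all of $g_{j+1}$ if there is no such point. In $\Sigma'$, the curve $g$ ends at a boundary point $b$, which either lies on the top or equals $b_{j+1}$.

Consider any piece $Q$. Both ends of $\hat Q$ lie on the left side. The interval of the left side between them contains $s_{j+1}$ but not $b$, so $\hat Q$ separates $s_{j+1}$ from $b$. The connected set $P_{j+1}\cup g$ contains both points, and so it meets $\hat Q$. Now $P_{j+1}$ avoids both $Q$ and $g_0,\dots,g_j$, and $g$ avoids $g_0,\dots,g_j$. Hence $g$ meets $Q$, necessarily at a port of $g_{j+1}$ in the interior of $Q$.

The $2^{j+1}-1$ pieces have disjoint interiors, and $g_{j+1}$ has exactly $2^{j+1}-1$ ports. Thus every piece contains exactly one of these ports, and all of them are used. This proves (a) for $j+1$. Cutting every piece at its port and adding $P_{j+1}$ gives $2^{j+2}-1$ pieces with the ends required in (b).

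The strands are the cross-cuts $\hat Q$ obtained for $j=w$. ∎

For a point $p$ of $\Sigma'$ that is not on a strand, let its *level* $\ell(p)$ be the number of strands that separate $p$ from the bottom side. The bottom has level $0$ and the top has level $D$. In particular, both copies of every point of a guard have level $D$. Therefore $\ell$ is well defined and locally constant on $\Sigma$ minus the strands.

By Lemma 6, every path other than a ruler path has a constant level, where for a choice path we disregard $a_i$ and its edge. The level is also defined at every corner of a lens, because a corner is either a terminal of such a path or does not belong to $G_0$.

**Lemma 7.** *The levels have the following properties.*

1. *For all $i\in[r]$, we have $\ell(p_{x_i})-U\in L_i$.*
2. *Consider a lens with corners $p,p'$ whose two edges have capacity $K+1$. Suppose that a transfer, floor, or guard path of level $c$ joins its center to a point outside the closed lens. Then $|\ell(p)-c|+|\ell(p')-c|\le K$.*

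*Proof.* Let $e$ be some $\Lambda_i$ or an edge of a lens. It is disjoint from the slits. By $(\ast)$ and Lemma 6, strands meet $e$ only in ports, and each port lies on at most one strand. So, as we move along $e$, the level changes only at ports on strands, and by at most one at each of them.

For the first statement, the choice path leaves $a_i$ through a port of $\Lambda_i$ with some number $j$, where $j-U\in L_i$. This port has level $\ell(p_{x_i})$. There are $j$ ports below it and $D-j$ above it, and the ends of $\Lambda_i$ have levels $0$ and $D$. Hence $\ell(p_{x_i})\le j$ and $D-\ell(p_{x_i})\le D-j$, that is, $\ell(p_{x_i})=j$.

For the second statement, the path must meet one of the two edges of the lens. It cannot do so at a corner, which is either a terminal of another path or not in $G_0$. So it uses a port of this edge. That port has level $c$, and at most $K$ other ports of the edge lie on strands. Following the edge from $p$ to $p'$ gives the inequality. ∎

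**Lemma 8.** *If the LIST INEQUALITIES instance has a bounded solution, then the DISJOINT PATHS instance has a solution.*

*Proof.* We identify the variables with their values. We first draw curves on $\Sigma$ that respect the capacities, and then move them into $G$.

*Short curves.* Let each guard follow its seam, so that it crosses each edge of the corresponding lens once. In the room of the triple $(x,y,z)=(x_i,y_i,z_i)$, draw three disjoint curves as in Figure 1.

- The choice curve runs from an interior point of $\Lambda_i$ to $p_x$ and crosses no edge.
- The transfer curve runs from $o_i$ to $c_i$ and crosses only the lower edge of $A_i$, once.
- The floor curve runs from $f_i$ to $c'_i$ and crosses only the lower edge of $B_i$, once.

*Long curves.* Let $\Delta_0$ be the part of the unglued rectangle between $\Lambda_1$ and $\Lambda_{r+1}$. We define a continuous piecewise linear function $\eta$ on $\Delta_0$. It equals $0$ on the bottom side and on the floor curves, and $D$ on the top side. In the room of $(x,y,z)$ it equals

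- $U+x$ on the choice curve, including $p_x$;
- $U+y$ at $p_y$ and $U+z$ at $p_z$;
- $U-z$ on the transfer curve, including $o_i$.

The points whose value has been fixed divide each edge outside the top and bottom sides into one or two parts. Interpolate linearly along each part. Then extend $\eta$ to $\Delta_0$ so that it is linear on the triangles of some triangulation.

For $j\in[D]$, choose a real number $\theta_j$ with $j-1<\theta_j<j$ that is not the value of a vertex of the triangulation. The set $\eta^{-1}(\theta_j)$ is a disjoint union of closed curves and cross-cuts of $\Delta_0$. Along each $\Lambda_i$, the function $\eta$ increases strictly from $0$ to $D$. So $\eta^{-1}(\theta_j)$ has exactly two points on the boundary of $\Delta_0$, and it contains a cross-cut $S_j$ from $\Lambda_1$ to $\Lambda_{r+1}$.

The curves $S_1,\dots,S_D$ are disjoint. They avoid the short curves and the vertices of $M$, where $\eta$ is an integer. Each meets each $\Lambda_i$ exactly once, and for $i\in[r]$ exactly $U+x_i$ of them do so below the start of the choice curve.

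Cut the ruler of Lemma 4 along $\lambda$, and map its two parts homeomorphically onto the two outer rooms. Do this so that slits and marked boundary points go to their namesakes, and the $D$ crossings with $\lambda$ go, in order, to the ends of $S_1,\dots,S_D$. This gives disjoint curves for the ruler pairs.

*Capacities.* The slits are met the permitted number of times by Lemma 4. Each $\Lambda_i$ with $i\in[r]$ is met exactly $D+1$ times. In general, a part of an edge whose ends have values $a$ and $b$ is met at most $|a-b|$ times by $S_1,\dots,S_D$. Each edge of a lens is also met at most once by a short curve. The number of its points on $S_1,\dots,S_D$ is at most
$$
\begin{aligned}
(x+z)+(y+z)&\le 2U &&\text{for } A_i,\\
(U-z)+(U+z)&=2U &&\text{for } B_i,\\
(D-U-u)+(D-U-v)&\le 2D-3U &&\text{for } C_{uv}.
\end{aligned}
$$
For the upper edges of $A_i$ and $B_i$ we used the triangle inequality. No curve meets the interior of a boundary edge. The remaining edges are not crossed by short curves and have end values in $[0,D]$, so their interiors are met at most $D$ times. All capacities are respected.

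*From curves to paths.* On each edge of $M$, move the points where the curves meet its interior to distinct ports, preserving their order. These points cut the curves into pieces, each running through one face. Replace each piece by the chord between its two moved ends.

Pieces in the same face do not cross, so their ends do not alternate on the circle, and their chords have no common interior point. We thus obtain paths of $G_0$ that are disjoint, except that the two guard paths of each seam share $e_2$. In $G$ these two paths use the two twins. The $i$-th choice curve now starts at port $U+x_i$ of $\Lambda_i$. This port is adjacent to $a_i$ because $x_i\in L_i$, and adding that edge completes the solution. ∎

**Lemma 9.** *If the DISJOINT PATHS instance has a solution, then so does the LIST INEQUALITIES instance.*

*Proof.* Give each variable $v$ the value $\ell(p_v)-U$. By the first part of Lemma 7, the lists are respected.

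Consider a triple $(x,y,z)=(x_i,y_i,z_i)$. Its transfer path has level $\ell(o_i)$ and its floor path has level $0$. Applying the second part of Lemma 7 to $A_i$ and to $B_i$ gives
$$\ell(p_x)+\ell(p_y)-2\ell(o_i)\le2U,\qquad \ell(o_i)+\ell(p_z)\le 2U.$$
Adding twice the second inequality to the first, we get $\ell(p_x)+\ell(p_y)+2\ell(p_z)\le6U$, that is, $x+y+2z\le2U$.

Finally, let $\{u,v\}\in\mathcal P$. The guard path from $e_2$ to $e_0$ has level $D$ and joins the center of $C_{uv}$ to a point outside this lens. By Lemma 7,
$$(D-\ell(p_u))+(D-\ell(p_v))\le 2D-3U,$$
that is, $u+v\ge U$. ∎

*Proof of Theorem 2.* Apply Lemma 3 and then the construction. By Lemmas 3, 8, and 9, the result is equivalent to the CSP instance. We have $r,q=O(\kappa)$ and $w=O(\log N)$, so $k=O(\kappa+\log N)$ by (1).

The map has $O(k)$ edges, each of capacity $O(N^2)$. Hence the numbers of ports, chords, and crossings are polynomial in $\kappa+N$. Placing the marked points at rational points of the circles, we can compute $G$ in time polynomial in $\kappa+N$. ∎

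## 4 SH Lower Bound

We now balance the two terms of Theorem 2 to obtain our main result.

**Theorem 10.** *A 3-SAT instance with $m$ clauses can be transformed, in time $2^{O(\sqrt{m\log m})}$, into an equivalent instance of DISJOINT PATHS with $k=O(\sqrt{m\log m})$ terminal pairs. Consequently, if the SH holds, then for no $\varepsilon>0$ can DISJOINT PATHS be solved in time $2^{O(k^{2-\varepsilon})}n^{O(1)}$.*

*Proof.* We may assume that every variable occurs at least once and at most three times. Indeed, replacing the occurrences of a variable by copies linked in a cycle of implications increases $m$ only by a constant factor.

Let $\rho=\Theta(\sqrt{m/\log m})$ be a power of two. Split the variables into $\rho$ groups of almost equal size, and do the same with the clauses. Form a bipartite multigraph on the groups, with one edge for each occurrence of a variable in a clause. Its maximum degree is some $B=O(m/\rho)=O(\sqrt{m\log m})$. By Kőnig's theorem, its edges can be partitioned into $B$ matchings in polynomial time.

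Identify the variable groups with the inputs, and the clause groups with the outputs, of the network of Theorem 1. Realize each matching by disjoint paths. Each occurrence now has a path from the group of its variable to the group of its clause. For a vertex $v$ of the network, let $X_v$ be the set of Boolean variables that have such a path through $v$. Then $|X_v|\le B$.

Create a CSP variable for each vertex $v$. Its admissible values encode the assignments of $X_v$. If $v$ is an output, we admit only the assignments that satisfy the clauses of its group, all of whose variables belong to $X_v$. For each edge $uv$ of the network, add a constraint requiring that both values are admissible and agree on $X_u\cap X_v$.

A satisfying assignment of the formula clearly gives a solution of the CSP. Conversely, the vertices $v$ for which $X_v$ contains a given variable induce a connected subgraph, since all paths of that variable start at the same input. So a solution of the CSP gives each variable a single truth value, and these values satisfy all clauses.

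The CSP has $\kappa=O(\rho\log\rho)=O(\sqrt{m\log m})$ constraints and domain size $N=2^B$. Theorem 2 now yields the first statement.

For the second, we may assume that $\varepsilon\le1$. An algorithm as in the statement would decide 3-SAT in time
$$2^{O((m\log m)^{1-\varepsilon/2})}\cdot2^{O(\sqrt{m\log m})}\le 2^{O(m^{1-\varepsilon/3})},$$
contrary to the SH. ∎

## 5 The Minor Containment Problem

In this section we consider the problem of deciding whether an $h$-vertex graph $H$ is a minor of an $n$-vertex graph. The reduction of Fomin et al. [9] excludes time $2^{o(h\log h)}n^{O(1)}$ under the ETH. We obtain a stronger bound under a weaker assumption.

**Theorem 11.** *If the SH holds, then for no $\varepsilon>0$ can one decide in time $2^{O(h^{2-\varepsilon})}n^{O(1)}$ whether a given $h$-vertex graph is a minor of a given $n$-vertex graph. The same is true for topological minors.*

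*Proof.* Let $G$ be a graph produced by Theorem 10, with terminal set $T=\{\tau_1,\dots,\tau_{2k}\}$.

We first show that every non-empty simple minor of $G$ has a vertex of degree at most $d=k+6$. After deleting the $r$ vertices $a_i$ and one twin for each of the $q$ seams, the graph is drawn on $\Sigma$. Hence it embeds in a closed surface of Euler characteristic at least $2-q$. By Euler's formula, a simple graph with $\nu$ vertices on this surface has at most $3\nu+3q$ edges, and so has a vertex of degree at most $q+6$. The deleted vertices add at most $r+q$ to this bound, and $r+2q\le k$ by (1).

Obtain $G'$ from $G$ by adding a clique $K$ on $d+6k+1$ vertices and joining each $\tau_i$ to exactly $d+2k+i$ of them. Let $H$ have vertex set $K\cup T$, all edges of $G'$ with an end in $K$, and one edge for each terminal pair. Then $h=O(k)$, and every vertex of $H$ has degree greater than $d+2k$. If the disjoint paths exist, then $G'$ contains a subdivision of $H$. It therefore suffices to show that they exist whenever $H$ is a minor of $G'$.

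Fix the branch sets of such a minor, and let $J$ be the set of vertices of $H$ whose branch sets avoid $K\cup T$. Suppose that $J\neq\varnothing$. Since $H[J]$ is a minor of $G$, some $v\in J$ has at most $d$ neighbors in $J$. As $T$ separates $K$ from $G-T$, the branch set of any other neighbor of $v$ contains a terminal. So $v$ has degree at most $d+2k$, a contradiction.

Thus each of the $h$ branch sets contains exactly one of the $h$ vertices of $K\cup T$. Those that meet $K$ are singletons, and the others lie in $G$. The branch set containing $\tau_i$ is adjacent to at most $(d+2k+i)+(2k-1)<|K|-1$ others. It therefore represents a terminal of $H$, say $\tau_{\pi(i)}$, and the singletons in $K$ represent the vertices of $K$.

Counting neighbors in $K$ gives $\pi(i)\le i$ for all $i$, so the permutation $\pi$ is the identity. For each terminal pair, the union of the two corresponding branch sets is connected in $G$ and contains both terminals. These unions are disjoint, and they contain the required paths. ∎

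## 6 Conclusions and Open Problems

We have shown that, under the SH, the parameter dependence of DISJOINT PATHS cannot be $2^{O(k^{2-\varepsilon})}$ for any $\varepsilon>0$. This rules out a single-exponential algorithm, but it does not determine the optimal dependence. In particular, our bound leaves room for a $2^{\mathrm{poly}(k)}n^{O(1)}$ algorithm on general graphs.

Our graphs are non-planar for two reasons: the seams, and the terminals $a_i$ that enforce the lists. It would be interesting to know whether both can be avoided, which would show that the $2^{O(k^2)}$ dependence of the planar algorithms [7, 17] is essentially optimal. The same terminals prevent a direct extension to edge-disjoint paths, since other paths could then pass through them. Finally, we do not know whether a single-exponential algorithm can be excluded assuming only $\mathrm{FPT}\ne\mathrm{W}[1]$.

## References

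1. I. Adler, S. G. Kolliopoulos, P. K. Krause, D. Lokshtanov, S. Saurabh, and D. M. Thilikos. Tight bounds for linkages in planar graphs. In *ICALP*, 2011.
2. I. Adler and P. K. Krause. A lower bound on the tree-width of graphs with irrelevant vertices. *J. Comb. Theory B*, 137, 2019.
3. V. E. Beneš. Optimal rearrangeable multistage connecting networks. *Bell Syst. Tech. J.*, 43, 1964.
4. H. L. Bodlaender, S. Thomassé, and A. Yeo. Kernel bounds for disjoint cycles and disjoint paths. *Theor. Comput. Sci.*, 412, 2011.
5. D. Byun and A. Matsubayashi. A faster algorithm for fewer vertex-disjoint paths parameterized by treewidth. arXiv:2609.29294, 2026.
6. D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos, and S. Wiederrecht. Optimal bounds for the $k$-disjoint paths problem. arXiv:2605.14902, 2026.
7. K. Cho, E. Oh, and S. Oh. Parameterized algorithm for the disjoint path problem on planar graphs: Exponential in $k^2$ and linear in $n$. In *SODA*, 2023.
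8. R. Curticapean, S. Döring, D. Neuen, and J. Wang. Can you link up with treewidth? In *STACS*, 2025.
9. F. V. Fomin, D. Lokshtanov, I. Mihajlin, S. Saurabh, and M. Zehavi. Computation of Hadwiger number and related contraction problems: Tight lower bounds. *ACM Trans. Comput. Theory*, 13, 2021.
10. R. M. Karp. On the computational complexity of combinatorial problems. *Networks*, 5, 1975.
11. K. Kawarabayashi, Y. Kobayashi, and B. Reed. The disjoint paths problem in quadratic time. *J. Comb. Theory B*, 102, 2012.
12. T. Korhonen, Mi. Pilipczuk, and G. Stamoulis. Minor containment and disjoint paths in almost-linear time. In *FOCS*, 2024.
13. S. Kumabe. Single-exponential FPT algorithms for Minimum Bisection and Matching Cut via a new unbreakable decomposition. arXiv:2611.05982, 2026.
14. M. Lampis, N. Melissinos, and M. Vasilakis. Parameterized Max Min Feedback Vertex Set. In *MFCS*, 2023. arXiv:2302.09604.
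15. F. T. Leighton. *Introduction to Parallel Algorithms and Architectures: Arrays, Trees, Hypercubes*. Morgan Kaufmann, 1992.
16. D. Lokshtanov, D. Marx, and S. Saurabh. Slightly superexponential parameterized problems. *SIAM J. Comput.*, 47, 2018.
17. D. Lokshtanov, P. Misra, Mi. Pilipczuk, S. Saurabh, and M. Zehavi. An exponential time parameterized algorithm for planar disjoint paths. In *STOC*, 2020.
18. D. Marx. Can you beat treewidth? *Theory Comput.*, 6, 2010.
19. MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, and J. Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.
20. B. Mohar and C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.
21. H. Molter. Running-time lower bounds under FPT $\neq$ W[1]. arXiv:2611.26080, 2026.
22. N. Robertson and P. D. Seymour. Graph minors. XIII. The disjoint paths problem. *J. Comb. Theory B*, 63, 1995.
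23. A. Schrijver. Finding $k$ disjoint paths in a directed planar graph. *SIAM J. Comput.*, 23, 1994.
24. R. E. Stearns and H. B. Hunt III. Power indices and easier hard problems. *Math. Syst. Theory*, 23, 1990.
25. M. Włodarczyk and M. Zehavi. Planar disjoint paths, treewidth, and kernels. In *FOCS*, 2023.
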